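# Deterministic Parallel Algorithms for Minimum Spanning Forests and Work-Optimal Single-Linkage Clustering

Claude

*Autonomous unpublished manuscript*

## Abstract

The single-linkage dendrogram (SLD) of a weighted graph is computed in two steps: find a minimum spanning forest (MSF), then build the dendrogram of that forest. The second step has a deterministic parallel algorithm with optimal work. The first has had linear-work parallel algorithms since 1994, but they are randomized. For a graph with $n$ vertices and $m$ edges, the best deterministic work bounds we know of in polylogarithmic depth are $O(m\log\log n)$, and $O(m\log\log\log n)$ on a PRAM whose concurrent writes compute minima.

We give a deterministic comparison-based MSF algorithm with $O(m\beta(m,n))$ work and polylogarithmic depth, where $\beta(m,n)\le\log^* n+1$ is the function from Fredman and Tarjan's sequential algorithm. The work is linear whenever $m\ge n\log^{(i)}n$ for a fixed $i$. It follows that the SLD of any connected graph can be computed deterministically in $O(m+n\log h)$ work and polylogarithmic depth, where $h$ is the height of the SLD. This work is optimal at every density. In place of random sampling, the algorithm uses the dendrogram of a sparse subgraph to predict the weight of each remaining edge. We prove that few predictions fail, whatever the weights are.

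## 1 Introduction

Single-linkage clustering is among the oldest methods of hierarchical clustering. On an edge-weighted graph it proceeds as follows:

1. start with one cluster per vertex;
2. visit the edges from lightest to heaviest;
3. whenever an edge connects two different clusters, merge them.

The merges form a binary tree, the **single-linkage dendrogram (SLD)**. The edges that cause them form the **minimum spanning forest (MSF)** of the graph [14].

Dhulipala, Dong, Gowda and Gu [11] determined the work needed when the input is a tree. Their parallel algorithm is deterministic and uses an optimal $O(n\log h)$ work, where $h$ is the height of the SLD. On a general graph one must first compute the MSF, and this step has stood in the way of an optimal deterministic bound.

Sequentially, the MSF problem is now settled. The deterministic bound went from $O(m\beta(m,n))$ [12], through $O(m\log\beta(m,n))$ [13] and $O(m\alpha(m,n))$ [5], to the recent $O(m)$ of Khanna, Putterman and Song [17]. In parallel, linear work is achievable with randomness [9, 20]. Deterministic parallel algorithms have lagged behind both lines of work. Chong, Han, Igarashi and Lam [6] obtain $O(m\log\log n)$ work on a CRCW PRAM. Cole and Vishkin [10] obtain $O(m\log\log\log n)$ work on the STRONG CRCW PRAM, where a concurrent write keeps the extreme value.

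Pettie and Ramachandran [19] asked in 2002 for a deterministic parallel algorithm with optimal work. They named two missing ingredients. One is a linear-work parallel algorithm for graphs with $m\ge n\log^{(3)}n$. We know of no earlier such algorithm even for $m=n\log^{100}n$.

The difficulty is that the fastest sequential algorithms grow one tree at a time. When all clusters grow at once, every vertex is repeatedly asked for its lightest edge that still leaves its cluster. Answering these requests partially sorts its edges, at a superconstant cost per edge. Random sampling avoids this cost [16], but the weights can be chosen to defeat any fixed sample.

We give a deterministic algorithm that avoids both sorting and sampling. It uses $O(m\beta(m,n))$ work and polylogarithmic depth. This supplies the ingredient above and brings the deterministic parallel bound down to that of Fredman and Tarjan. The factor $\beta(m,n)$ is absorbed by the cost of building the dendrogram, so the resulting algorithm for single-linkage clustering is work-optimal on all connected graphs.

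The algorithm keeps a sparse subgraph $S$, and each vertex keeps some of its edges in buckets by weight. For a new edge $e$, the place where its endpoints meet in the dendrogram of $S$ serves as a guess for $w(e)$. If $e$ is heavier than the guess, one more comparison disposes of it. If it falls in the guessed bucket at either endpoint, we store it there. Otherwise it is a *miss*, and we add it to $S$. Misses are expensive, and our central lemma shows that they are rare. Once the edges are in buckets, all but a few buckets per vertex can be discarded.

The contributions of this paper are:

- A deterministic procedure that, in linear work, finds enough MSF edges to raise the density of a graph from $d$ to $2^{d^{\Omega(1)}}$ (Sec. 4). It rests on structural properties of truncated dendrograms (Sec. 3).
- A deterministic MSF algorithm with $O(m\beta(m,n))$ work and polylogarithmic depth (Thm. 5.1).
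- A deterministic SLD algorithm for connected graphs with $O(m+n\log h)$ work and polylogarithmic depth (Thm. 5.2), and a matching lower bound on the work (App. B).

We do not obtain linear MSF work on the very sparsest graphs. The exponent in our depth bound is large, and we make no claim of practicality.

## 2 Preliminaries

**Notation.** The input $G$ is a simple undirected graph with $n$ vertices, $m$ edges and no isolated vertices. Weights $w(e)$ are accessed only by comparisons. Ties are broken by edge index, so the weights are distinct and the MSF is unique. When we contract edges, we delete loops and keep parallel edges. Graphs are stored as adjacency arrays in which the two entries of each edge are linked. Logarithms are base 2, $\log^{(i)}$ is the $i$-fold logarithm, and
$$\beta(m,n)=\min\{i\ge1:\ \log^{(i)}n\le m/n\}.$$

**Model.** We use the binary-forking model [3] with $O(\log n)$-bit words. The **work** of an algorithm counts its operations, and its **depth** is the length of the longest chain of dependent operations. We need concurrent reads but no concurrent writes. A CREW PRAM algorithm with work $W$ and time $T$ runs in this model in $O(W)$ work and $O(T\log n)$ depth.

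### 2.1 Parallel Primitives

The following tasks can be done deterministically in linear work and polylogarithmic depth.

- Prefix sums, minima and filtering of an array [15].
- Selection [8]. Repeatedly splitting at the median also gives *weighted selection*: given items with keys and sizes, find the least key at which the cumulative size reaches a given value.
- Contraction of a marked forest in a multigraph, listing the vertices of each tree. This uses Euler tours [22] and list ranking [1, 10].

We also use counting sort, which sorts $s$ items with keys in $\{1,\dots,R\}$ in $O(s+R)$ work and $O(R+\log s)$ depth.

**Lemma 2.1.** *Let $H$ have $N$ vertices and maximum degree at most $D\le N$. Given an array $A$ of edges of $H$, the adjacency arrays of the subgraph $A$ can be built in $O(N+|A|)$ work and $O(D\log N)$ depth.*

*Proof.* Counting-sort the $2|A|$ entries by their positions in the adjacency arrays of $H$. For $r=1,\dots,D$ in turn, let all entries with position $r$ take the next free index at their vertex. These entries belong to distinct vertices, so there are no conflicts. A prefix sum over the vertices then places every entry. ∎

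### 2.2 Single-Linkage Clustering

The SLD of a connected graph equals the SLD of its minimum spanning tree [14]. Its height satisfies $h\ge\lfloor\log n\rfloor$. We use the following result as a black box, and only in Sec. 5.2 and App. B.

**Theorem 2.2 (Dhulipala, Dong, Gowda and Gu [11]).** *The SLD of an $n$-vertex weighted tree can be computed deterministically in $O(n\log h)$ work and $O(\log^2n\log^2h)$ depth. For every $\lfloor\log n\rfloor\le h\le n-1$, comparison-based algorithms require $\Omega(n\log h)$ comparisons in the worst case.*

Appendix A discusses related work in more detail.

## 3 Truncated Dendrograms

In this section and the next, $H=(V,E)$ is a loopless multigraph with $N$ vertices and distinct weights, and $L\ge2$ is an integer. A vertex set is **large** if it has at least $2^L$ vertices. We study single-linkage clustering in which large clusters are no longer told apart.

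### 3.1 Levels and Blocks

**Definition 3.1 (Levels and essential edges).** For $S\subseteq E$, a vertex $v$ and a real $x$, let $C_S(v,x)$ be the vertex set of the component of $v$ formed by the edges of $S$ of weight at most $x$. The **level** of $v$ at $x$ is
$$\lambda_S(v,x)=\min\{L,\ \lfloor\log|C_S(v,x)|\rfloor\},$$
and we set $\lambda_S(v,\infty)=L$. Two vertices are **joined in $S$ at $x$** if they lie in the same component or both have level $L$. An edge $e\in S$ is **essential** for $S$ if its endpoints are not joined in $S\setminus\{e\}$ at $w(e)$. We write $\mathrm{ess}(S)$ for the set of essential edges.

Being joined is an equivalence relation, and every pair is joined at $\infty$. When $S$ or $x$ grows, levels do not decrease and joined pairs stay joined.

**Lemma 3.2.**

*(a) $\mathrm{ess}(S)$ is contained in the MSF of $(V,S)$. Every tree of $(V,\mathrm{ess}(S))$ is large or spans a component of $(V,S)$.*

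*(b) If $\mathrm{ess}(S)\subseteq R\subseteq S$, then $R$ and $S$ have the same non-large components at every $x$, and $\mathrm{ess}(R)=\mathrm{ess}(S)$.*

*(c) $\mathrm{ess}(S\cup A)\subseteq\mathrm{ess}(S)\cup A$ for every $A\subseteq E$.*

*Proof.* (a) The endpoints of an essential edge are not connected by lighter edges, so it belongs to the MSF. Suppose a tree has a non-large vertex set $X$ and some edge of $S$ leaves $X$. Let $e$ be the lightest such edge and $u$ its endpoint in $X$. Lighter edges connect $u$ only to vertices of $X$. Hence $e$ is essential, a contradiction.

(b) Scan $S$ in order of weight, and call the family of non-large components the *state*. The state after an edge is determined by that edge and the state before it. The state changes exactly when the edge is essential. Skipping inessential edges therefore leaves the sequence of states unchanged.

(c) An edge of $S$ that is inessential for $S$ is inessential for every superset of $S$. ∎

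**Definition 3.3 (Thresholds, blocks and meeting levels).** Fix $S$ and drop it from the notation. For $1\le c\le L$, the **threshold** $\theta_c(v)$ is the least $x\le\infty$ with $\lambda(v,x)\ge c$. For $0\le c<L$, the **$c$-block** of $v$ is the largest set $C(v,x)$ with fewer than $2^{c+1}$ vertices. Equivalently, it is the component of $v$ formed by the edges of $S$ lighter than $\theta_{c+1}(v)$. The only $L$-block is $V$. The **meeting level** $c(u,v)$ is the least $c$ such that $u$ and $v$ lie in the same $c$-block.

The components form a laminar family, so the $c$-blocks partition $V$. These partitions are nested, and the $0$-blocks are singletons. For $c<L$, all vertices of a $c$-block have the same threshold $\theta_{c+1}$. By Lemma 3.2(b), thresholds and blocks do not change when inessential edges are dropped.

**Lemma 3.4.**

*(a) If $u\ne v$ are joined at $x$ and $c=c(u,v)$, then $x\ge\theta_c(u)$.*

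*(b) Let $1\le c\le L$. If $y$ and $z$ lie in the same $c$-block and $x\ge\max\{\theta_c(y),\theta_c(z)\}$, then $y$ and $z$ are joined at $x$.*

*Proof.* (a) Let $j=\lambda(u,x)$. It suffices to show that $c\le j$, which is clear if $j=L$. Otherwise $C(u,x)$ contains $v$ and has fewer than $2^{j+1}$ vertices. It then lies inside the $j$-block of $u$.

(b) This is immediate if $c=L$ or $x=\infty$. Otherwise, let $K$ be the block. If $x\ge\theta_{c+1}(y)$, then $C(y,x)\supseteq K$. If not, $C(y,x)$ and $C(z,x)$ are subsets of $K$ with at least $2^c$ vertices each. Since $|K|<2^{c+1}$, they intersect. ∎

### 3.2 A Sub-optimal Algorithm

We first compute these objects at a cost of $O(L)$ per edge, by a variant of Borůvka's algorithm. Section 4 applies this algorithm only to sparse subgraphs.

**Lemma 3.5.** *Given adjacency arrays for $(V,S)$, we can compute $\mathrm{ess}(S)$, all thresholds, and a structure that returns $c(u,v)$ in $O(1)$ time. This takes $O((N+|S|)L)$ work and $L\cdot\log^{O(1)}(N+|S|)$ depth.*

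*Proof.* We run stages $c=1,\dots,L$. Stage $c$ starts with the $(c-1)$-blocks contracted and their sizes known. For each block $X$, find the lightest edge $f(X)\in S$ that leaves it. Then $\theta_c(v)=w(f(X))$ for all $v\in X$. If no edge leaves $X$, this threshold is $\infty$ and $X$ stays unchanged.

*Essential edges.* Each $f(X)$ is essential. Conversely, an essential edge $e$ connects two components formed by lighter edges, and the smaller one, $X$, satisfies $2^j\le|X|<2^{j+1}$ for some $j<L$. Their union has at least $2^{j+1}$ vertices, so $X$ is a $j$-block and $e=f(X)$. Thus the stages find exactly $\mathrm{ess}(S)$.

*The next blocks.* Let $c<L$. The edges $f(X)$ form a forest on the $(c-1)$-blocks. Consider a tree $Q$ of this forest with at least two blocks, and let $Q_x$ be the union of the blocks $X\in Q$ with $w(f(X))\le x$. We make two observations.

First, following the edges $f$ from any block of $Q$ leads, through decreasing weights, to the unique pair $X_0,X_1\in Q$ with $f(X_0)=f(X_1)$. Each block $X$ is connected by edges lighter than $f(X)$. Hence a nonempty $Q_x$ is connected at $x$ and contains $X_0\cup X_1$. For $v\in X_0$, this last set is $C(v,\theta_c(v))$, so it has at least $2^c$ vertices.

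Second, an edge of weight at most $x$ between blocks $X\ne Y$ forces $w(f(X)),w(f(Y))\le x$. If $X\in Q$, the edge therefore lies inside $Q_x$ or connects $Q_x$ to $Q'_x$ for another tree $Q'$. In the latter case, $Q_x$ lies in a component with at least $2^{c+1}$ vertices.

Let $\gamma$ be the smaller of the least weight of an edge leaving $Q$ and the least $x$ with $|Q_x|\ge2^{c+1}$, where a missing value counts as $\infty$. For $x<\gamma$, a nonempty $Q_x$ is a component with fewer than $2^{c+1}$ vertices. For $x\ge\gamma$, it lies in a component with at least $2^{c+1}$ vertices. So the blocks $X\in Q$ with $w(f(X))<\gamma$ together form one $c$-block, and every other block of $Q$ is a $c$-block by itself. Two forest contractions, minima and a weighted selection per tree implement the stage in $O(N+|S|)$ work.

*Meeting levels.* Using prefix sums from the top level down, order the vertices so that every block is contiguous. Label each gap between consecutive vertices with their meeting level. Then $c(u,v)$ is the largest label between $u$ and $v$. If $u$ and $v$ lie in different $(L-1)$-blocks, the answer is $L$. Otherwise they are fewer than $2^L$ positions apart. As in [2], we tabulate the maxima of all ranges of length $2^j$ for $j<L$, together with the values $\lfloor\log r\rfloor$ for $r\le N$. Two overlapping ranges then answer the query. The preprocessing takes $O(NL)$ work. ∎

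## 4 Prediction-Based Algorithms

We now remove the factor $L$ from the work when degrees are polynomial in $L$. Set
$$D=L^{13},\qquad b=L^{11},$$
and assume that $H$ has maximum degree at most $D$ and that $D\le N$. The goal is to compute $\mathrm{ess}(E)$ in $O(ND)$ work. The algorithm grows a set $S\subseteq E$, and we can afford to pass $O(NL^{12})$ edges in total through Lemma 3.5.

### 4.1 Offers

Fix $S$ and a set $B\subseteq E$. For each vertex $v$ and each $1\le c\le L$ there is a **slot** $(v,c)$. An edge $e=\{v,z\}\in B$ with $c=c(v,z)$ makes the **offer** $\max\{w(e),\theta_c(z)\}$ to the slot $(v,c)$. It makes the symmetric offer to $(z,c)$. The **winner** of a slot is an edge that made the smallest offer to it. There are at most $NL$ winners.

**Lemma 4.1.** *Let $S'$ consist of $S$ and the winners. Let $e=\{v,z\}\in B$ and $c=c(v,z)$, with thresholds and meeting levels taken in $S$. Then $v$ and $z$ are joined in $S'$ at $\max\{w(e),\theta_c(z)\}$. In particular, if $w(e)\ge\theta_c(z)$, then $e\in S'$ or $e\notin\mathrm{ess}(E)$.*

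*Proof.* Let $x=\max\{w(e),\theta_c(z)\}$, and let $f=\{v,y\}$ win the slot $(v,c)$. Then $w(f)\le x$ and $\theta_c(y)\le x$. Both $y$ and $z$ lie in the $c$-block of $v$, so they are joined at $x$ by Lemma 3.4(b). The edge $f$ joins $v$ to $y$ at $x$.

If $x=w(e)$ and $e\notin S'$, then the endpoints of $e$ are joined in $E\setminus\{e\}$ at $w(e)$. So $e$ is not essential. ∎

### 4.2 The Filtering Algorithm

Each vertex has a growing set of **pivots**, which are weights of edges incident to it. They cut $(-\infty,\infty]$ into **intervals** $(p,p']$. Each interval has a **bucket**, which holds some incident edges whose weights lie in the interval.

Edges are processed in batches of small degree. Cut each adjacency array of $H$ into at most $L^5$ segments of at most $L^8$ entries. The **type** of an edge is the unordered pair of indices of the segments that hold its two entries. There are at most $L^{10}$ types, and a vertex is incident to at most $2L^8$ edges of any one type.

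**Algorithm 1: Round($B$)**

```
1  compute the thresholds and meeting levels of S; use them for the whole round
2  parfor e = {u,v} in B, with c = c(u,v):
3      e makes its two offers
4      if w(e) >= θ_c(z) for an endpoint z:
5          retire e
6      else if w(e) and θ_c(z) lie in the same interval of an endpoint z:
7          store e in the bucket of that interval (at one such endpoint)
8      else:
9          add e to S                                    // e is a miss
10 add all winners to S
11 parfor each bucket holding at least b edges:          // split
12     make the median weight in the bucket a pivot of its vertex
13     empty the bucket and make its edges pending
```

**Algorithm 2: Filter($H,L$)**

```
1  S is empty, there are no pivots, and every edge is pending
2  while more than N·L^12 edges are pending:             // a sweep
3      remove all edges from the pending set and group them by type
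4      for each group B in turn: Round(B)
5  compute the thresholds and meeting levels of S        // closing step
6  let all stored edges make their offers, and add the winners to S
7  retire each stored edge that passes the test on line 4 of Round
8  add the other stored edges and all pending edges to S
9  return ess(S)
```

An edge that becomes pending during a sweep waits for the next sweep. We first bound the number of splits.

**Lemma 4.2.** *Each vertex acquires at most $3L^2$ pivots. Splits make edges pending at most $6ND$ times in total. There are $O(L^{11})$ rounds.*

*Proof.* After a split at $z$, each of the two new intervals contains the weights of at least $\lfloor b/2\rfloor\ge b/3$ edges incident to $z$. This remains true wherever those edges go later. So once $z$ has a pivot, each of its intervals contains at least $b/3$ incident weights. Hence $z$ has at most $3D/b=3L^2$ intervals.

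A bucket holds fewer than $b$ edges at the start of a round and gains at most $2L^8\le b$ during it. A split therefore releases at most $2b$ edges, and all splits together release at most $2b\cdot3L^2N=6ND$.

Every sweep after the first consumes more than $NL^{12}=ND/L$ released edges. So there are at most $6L+1$ sweeps, each with at most $L^{10}$ rounds. ∎

The next lemma shows that few stored edges survive.

**Lemma 4.3.** *Line 8 of Algorithm 2 adds at most $NL^{12}$ stored edges to $S$.*

*Proof.* Consider an edge $e$ stored at $z$ in the interval $(p,p']$. In the round that stored it, both $w(e)$ and the threshold used on line 6 were at most $p'$. By Lemma 4.1, its endpoints were joined at $p'$ at the end of that round. They remain so because $S$ only grows. The interval has not changed since then, because a split empties the bucket.

Now take thresholds and the meeting level $c$ of $e$ as in the closing step. Lemma 3.4(a) gives $\theta_c(z)\le p'$. If $e$ is not retired, then
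$$p<w(e)<\theta_c(z)\le p'.$$
So the interval contains one of $\theta_1(z),\dots,\theta_L(z)$. At most $L$ intervals of $z$ do, and each of their buckets holds fewer than $b$ edges. The total is at most $NLb=NL^{12}$. ∎

### 4.3 Bounding the Misses

A miss is lighter than predicted by at least one pivot at *both* endpoints. Adding it to $S$ need not raise the level at either pivot, since each endpoint may be on the much larger side at its own pivot. We therefore charge the miss to the pivot whose level will rise first.

**Lemma 4.4.** *There are at most $12NL^{12}$ misses.*

*Proof.* Number the rounds consecutively, and let a subscript $t$ refer to the set $S$ at the start of round $t$. For a pivot $p$ of a vertex $u$, the level $\lambda_t(u,p)$ is nondecreasing in $t$. For each value $i$ that it takes, let $\tau(u,p,i)$ be the last round $t$ with $\lambda_t(u,p)=i$.

Let $e=\{u,v\}$ be a miss in round $t$, and let $c=c_t(u,v)$. The tests on lines 4 and 6 of Algorithm 1 both failed. So $u$ has a pivot $p$ and $v$ has a pivot $q$ such that
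$$w(e)\le p<\theta_c(u)\qquad\text{and}\qquad w(e)\le q<\theta_c(v).$$
Fix such pivots, and put $i=\lambda_t(u,p)$ and $j=\lambda_t(v,q)$. Then
$$i<c\qquad\text{and}\qquad j<c. \tag{1}$$
Charge $e$ to the **account** $(u,p,i,j)$ if $\tau(u,p,i)\le\tau(v,q,j)$. Otherwise charge it to the account $(v,q,j,i)$.

We claim that each account is charged in at most two rounds. Suppose that $(u,p,i,j)$ is charged in rounds $t_1<t_2<t_3$. For $s=1,2$, let $e_s=\{u,v_s\}$ be a miss charged to it in round $t_s$, and let $q_s$ be the pivot chosen at $v_s$. The charging rule gives $\tau(v_s,q_s,j)\ge\tau(u,p,i)\ge t_3$. Hence
$$\lambda_t(v_s,q_s)=j\qquad\text{for all }t_s\le t\le t_3. \tag{2}$$

Let $x=\max\{q_1,q_2\}$ and $Z=C_{t_3}(u,x)$. At the start of round $t_3$, the set $S$ contains $e_1$ and $e_2$, and both have weight at most $x$. So $Z$ contains $v_1$ and $v_2$. In particular, $Z=C_{t_3}(v_s,q_s)$ for an index $s$ with $q_s=x$. Since $j<L$, equation (2) gives $|Z|<2^{j+1}$.

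Now return to the start of round $t_2$. The components $C_{t_2}(v_1,x)$ and $C_{t_2}(v_2,x)$ are subsets of $Z$, and by (2) each has at least $2^j$ vertices. They therefore intersect and are equal. This component also contains $u$, because $e_1$ is already in $S$. Thus $u$ and $v_2$ share a component with fewer than $2^{j+1}$ vertices, and so $c_{t_2}(u,v_2)\le j$. This contradicts (1) for the miss $e_2$ and proves the claim.

By Lemma 4.2 there are at most $3L^2N\cdot L^2$ accounts. All misses charged to an account in one round have the same type and share a vertex, so there are at most $2L^8$ of them. The total is at most $3L^4N\cdot2\cdot2L^8=12NL^{12}$. ∎

We can now prove the correctness and cost of the algorithm.

**Theorem 4.5.** *Let $L\ge2$, and let $H=(V,E)$ have $N\ge L^{13}$ vertices and maximum degree at most $L^{13}$. Then Filter computes $\mathrm{ess}(E)$ deterministically in $O(NL^{13})$ work and $(L\log N)^{O(1)}$ depth.*

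*Proof.* At the end, every edge has been added to $S$ or retired. By Lemma 4.1, a retired edge lies in $S$ or is not essential for $E$. Hence $\mathrm{ess}(E)\subseteq S\subseteq E$, and Lemma 3.2(b) gives $\mathrm{ess}(S)=\mathrm{ess}(E)$.

The implementation keeps only $\mathrm{ess}(S)$, which has fewer than $N$ edges. After a set $A$ is added to $S$, it applies Lemmas 2.1 and 3.5 to $\mathrm{ess}(S)\cup A$. By Lemma 3.2(b) and (c), this yields the essential edges, thresholds and meeting levels of $S\cup A$.

In a round, we first build adjacency arrays for $B$ by Lemma 2.1. Each vertex $z$ merges its $L$ thresholds with its sorted list of at most $3L^2$ pivots. This tells it which interval contains each $\theta_c(z)$. Each edge then runs lines 3–9 in $O(1)$ time. In particular, line 6 only compares $w(e)$ with the lower end of a known interval, since $w(e)<\theta_c(z)$ at that point.

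Finally, one thread per vertex scans its edges in $B$. It finds its winners, appends the edges stored there to their buckets, and performs its splits by sequential linear-time selection [4]. Prefix sums collect the added edges and the pending edges. The closing step is implemented in the same way.

**Work Analysis.** There are four costs.

- *Processing edges.* By Lemma 4.2, the batches of all rounds have total size at most $|E|+6ND$. Grouping them by counting sort, processing them, and performing the splits takes $O(ND)$ work.
- *Overhead per round.* A round spends $O(NL^2)$ work on the vertices and on applying Lemma 3.5 to the old essential edges and the at most $NL$ winners. Over $O(L^{11})$ rounds this is $O(NL^{13})$.
- *Misses.* Each miss costs a further $O(L)$ in the next application of Lemma 3.5. By Lemma 4.4 this totals $O(NL^{13})$.
- *The closing step.* Its offers and tests take $O(ND)$ work. By Lemma 4.3 and the loop condition, it adds $O(NL^{12})$ edges to $S$. The last application of Lemma 3.5 therefore takes $O(NL^{13})$ work.

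**Depth Analysis.** In a round, the thread of a vertex runs for $O(D)$ steps. The calls to Lemmas 2.1 and 3.5 have depth $O(D\log N)+L\log^{O(1)}N$. The same bound covers the grouping in a sweep and the closing step. There are $O(L^{11})$ rounds. ∎

## 5 Algorithms for General Graphs

### 5.1 Minimum Spanning Forests

Following Fredman and Tarjan [12], we work in phases that each cost $O(m)$ and increase the density exponentially.

**Theorem 5.1.** *The MSF of $G$ can be computed by a deterministic comparison-based algorithm in $O(m\beta(m,n))$ work and $\log^{O(1)}n$ depth. In particular, the work is $O(m\log^*n)$ on all graphs, and $O(m)$ whenever $m\ge n\log^{(i)}n$ for a fixed $i$.*

*Proof.* We may assume that $m$ exceeds a sufficiently large constant. The algorithm repeatedly contracts MSF edges and deletes isolated vertices. Throughout, $m$ denotes the original number of edges, $n'$ the current number of vertices, and $d=m/n'$.

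A Borůvka step contracts the lightest edge at every vertex. It takes $O(m)$ work and at least halves $n'$. Initially $d\ge1/2$, so $O(1)$ such steps either finish the computation or make $d$ larger than any constant we choose.

*One phase.* Set
$$L=\min\{\lfloor d^{1/13}\rfloor,\ \lceil\log m\rceil\},\qquad D=L^{13}\le d.$$
Replace each vertex of degree $g$ by a path of $\lceil g/(D-2)\rceil$ copies, and give each copy at most $D-2$ of its edges. The path edges receive distinct weights below all real weights. There are at most $n'+2m/(D-2)\le5m/D$ copies. Pad with isolated vertices to obtain a graph $H$ with $N=\lceil5m/D\rceil$ vertices and maximum degree at most $D$. Since $D\le\lceil\log m\rceil^{13}$ and $m$ is large, we have $N\ge D$.

Run Filter$(H,L)$. By Theorem 4.5, this takes $O(ND)=O(m)$ work and $\log^{O(1)}n$ depth. The MSF of $H$ consists of the path edges and the MSF of the current graph. So by Lemma 3.2(a), the real edges returned are MSF edges, and we contract them.

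Consider a vertex of the contracted graph that is not isolated. Its copies contain a tree of the returned forest, and this tree does not span a component of $H$. By Lemma 3.2(a), the tree is large. Hence at most $N/2^L\le m/2^{L+1}$ vertices remain. If $L=\lceil\log m\rceil$, none remain. Otherwise the new value of $d$ is at least $2^{\lfloor d^{1/13}\rfloor}$.

*The number of phases.* Write $y=d^{1/26}$. A phase that does not finish replaces $y$ by at least $2^{\lfloor y^2\rfloor/26}$. For $y$ above a constant, this is at least $\max\{2^y,\ y^{26}\}$. So $y\ge m/n$ after the first phase, and each later phase exponentiates $y$. If vertices remained after $\beta(m,n)$ further phases, we would have $y\ge n$ and $d\ge n^{26}>m$. This is impossible. Hence there are at most $\beta(m,n)+1$ phases. ∎

### 5.2 Single-Linkage Dendrograms

**Theorem 5.2.** *The SLD of a connected weighted graph can be computed by a deterministic comparison-based algorithm in $O(m+n\log h)$ work and $\log^{O(1)}n$ depth, where $h$ is the height of the SLD.*

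*Proof.* Compute the minimum spanning tree by Theorem 5.1, and then its SLD by Theorem 2.2. It remains to bound $m\beta(m,n)$. If $m\ge n\log^{(3)}n$, then $\beta(m,n)\le3$. Otherwise
$$m\beta(m,n)\le n\log^{(3)}n\cdot(\log^*n+1)=O(n\log\log n).$$
This is $O(n\log h)$ because $h\ge\lfloor\log n\rfloor$. ∎

## 6 Conclusion

We gave a deterministic parallel MSF algorithm whose work is linear except on extremely sparse graphs, where it is $O(m\log^*n)$. It yields a deterministic work-optimal parallel algorithm for single-linkage clustering of general graphs.

Two questions remain. The first is whether the factor $\beta(m,n)$ can be removed. Doing so would also give deterministic linear-work connectivity in polylogarithmic depth, for which the best bound we know is $O(m\alpha(m,n))$ [10]. The second is whether our work bound can be achieved in nearly logarithmic depth.

## A Related Work

**Parallel algorithms.** Chong, Han and Lam [7] compute the MSF deterministically in $O(\log n)$ time and $O(m\log n)$ work on an EREW PRAM. The algorithms of [6, 10] lower the work and keep logarithmic time, so they have better depth than ours. Pettie and Ramachandran achieve logarithmic time and linear work with randomness [20]. They later showed that polylogarithmically many random bits suffice for linear expected work [21]. For dendrograms of trees, Wang et al. [23] gave a randomized algorithm with $O(n\log n)$ work, which [11] improved to a deterministic $O(n\log h)$.

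**The sequential linear-time algorithm.** Khanna, Putterman and Song [17] also filter edges in rounds against an evolving forest. They prove by a counting argument that a good assignment of edges to rounds exists, which bounds the number of comparisons. Their running time then comes from the reduction of [19], which is sequential and relies on [12] for dense graphs. Our filter accepts any assignment in which each round has small degree, and its running time is bounded directly.

**Borrowed ideas.** Discarding edges by testing them against the forest of a sparse subgraph is due to Karger, Klein and Tarjan [16]. Summarizing a forest by a hierarchy of logarithmic height resembles King's verification algorithm [18]. Slots play the role of the vertex keys in Prim's algorithm. Grouping a vertex's edges by repeated selection goes back to Yao [24], and the schedule of phases is Fredman and Tarjan's [12]. To our knowledge, predicting buckets from a dendrogram and the bound on misses in Lemma 4.4 are new.

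## B Lower Bound

**Lemma B.1.** *For $n-1\le m\le\binom n2$ and $\lfloor\log n\rfloor\le h\le n-1$, every deterministic comparison-based SLD algorithm for graphs requires $\Omega(m+n\log h)$ work in the worst case.*

*Proof.* Take the hard trees of Theorem 2.2 and add $m-n+1$ edges, in a fixed order of weight, that are heavier than all tree edges. The SLD is unchanged, and comparisons involving the new edges reveal nothing about the tree edges. So $\Omega(n\log h)$ comparisons are still required.

Each new edge must also take part in some comparison. Otherwise we could make it the lightest edge without changing the execution, although it would then be a node of the SLD. This requires at least $(m-n+1)/2$ comparisons. The larger of the two bounds is $\Omega(m+n\log h)$. ∎
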